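\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\TF}{\operatorname{TF}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\allowdisplaybreaks

\title{KPZ exponents in the corner growth model\\ without exact solvability}
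\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In planar last-passage percolation, the passage time is expected to fluctuate on the scale $n^{1/3}$ and the geodesic on the scale $n^{2/3}$ for a broad range of weights. We study the corner growth model with nonnegative i.i.d.\ weights whose upper tail is of exponential type and whose law is otherwise arbitrary. Up to powers of $\log n$, we prove that in every direction the variance of the passage time and the transversal fluctuation of the geodesic have the same order, and we express this order through the shape function. The exponents $1/3$ and $2/3$ follow in every direction of nondegenerate curvature. With no hypothesis on the shape function, we prove that they are lower bounds in almost every direction, and that they are attained in every interval of directions on which the shape function is not affine. The proof rests on an exact identity for general weights, which writes the growth of passage time increments as a sum of nonnegative terms over the sites where two geodesics merge.
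\end{abstract}

\section{Introduction and results}

Universality is the prediction that the large-scale fluctuations of a random system forget its microscopic details. For sums of independent random variables, this is the central limit theorem. For planar random growth, Kardar, Parisi and Zhang (KPZ) \cite{KPZ} predicted a different universal behavior. When growth is described by optimal paths in a random environment, the prediction includes two exponents. Over distance $n$, the optimal value should fluctuate on the scale $n^{\chi}$ with $\chi=1/3$, and the optimal path should have transversal fluctuation $n^{\xi}$ with $\xi=2/3$.

In exactly solvable models these exponents are known, and so are much finer facts. For example, Shen \cite{Shen} obtained lower bounds of optimal order for the probability of a large transversal fluctuation at a prescribed level, using the independent increments of Busemann functions. That paper recalls the conjecture that the exponent $2/3$ persists beyond exponential weights. For general weights the increments are not expected to be independent, and their law is unknown. This conjecture is the subject of the present paper.

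\subsection{The corner growth model}

Let $\{\omega_{\mathbf z}\}_{\mathbf z\in\Z^2}$ be independent copies of a nonnegative random variable $\omega$ with mean $m$. We assume that for some $\theta_0,c_0>0$,
\begin{align}
&\E e^{\theta_0\omega}<\infty, \tag{A1}\label{A1}\\
&\P(\omega>t+1)\ge c_0\,\P(\omega>t)\qquad\text{for all }t\in\R. \tag{A2}\label{A2}
\end{align}
These conditions concern only the upper tail, and atoms are allowed. They hold for all gamma and negative binomial laws, and for every law on $[0,\infty)$ whose tail is within constant factors of $e^{-at}$.

For $\mathbf x\le\mathbf y$, the last-passage value $G_{\mathbf x,\mathbf y}$ is the maximum of $\sum_{\mathbf z\in\gamma}\omega_{\mathbf z}$ over up-right paths $\gamma$ from $\mathbf x$ to $\mathbf y$. A maximizing path is a \emph{geodesic}. We abbreviate
\[
G_n(a,y)=G_{(a,1),(y,n)},\qquad G_n(y)=G_n(0,y).
\]
For a direction $s>0$, let $T_n=G_n(\fl{ns})$. Let $\Gamma_r$ be the last column that the rightmost geodesic of $T_n$ visits in row $r$. The transversal fluctuation at the midpoint is
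\[
\TF_n=\E\big|\Gamma_{\fl{n/2}}-ns/2\big|.
\]

\subsection{The shape function and its fluctuation scale}

By \cite[Theorems 2.4 and 5.1]{Martin}, $T_n/n$ converges almost surely, uniformly for $s$ in bounded sets, to a continuous concave \emph{shape function} $g$ on $[0,\infty)$. It satisfies $g(s)=sg(1/s)$ and
\begin{equation}\label{martin}
g(s)=m+2\sqrt{s\Var\omega}+o(\sqrt s)\qquad\text{as }s\downarrow0.
\end{equation}
Its convex dual is
\[
H(\lambda)=\sup_{s\ge0}\{g(s)-\lambda s\}.
\]
By \eqref{martin} and symmetry, $H$ is finite exactly on $(m,\infty)$ and tends to infinity as $\lambda\downarrow m$. We call $\lambda$ a \emph{tilt}, and we call $(\lambda,s)$ a \emph{dual pair} if $H(\lambda)=g(s)-\lambda s$, that is, if $\lambda$ is a slope of $g$ at $s$. Every $s>0$ and every $\lambda>m$ belongs to a dual pair.

Write $\Delta_\eps H(\lambda)=H(\lambda+\eps)-2H(\lambda)+H(\lambda-\eps)$. Define $\sigma_n=\sigma_n(\lambda)$ as the unique solution $\sigma>1/(\lambda-m)$ of
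\begin{equation}\label{sigma}
n\,\Delta_{1/\sigma}H(\lambda)=\sigma .
\end{equation}
If $0<H''(\lambda)<\infty$, then $\sigma_n\sim(H''(\lambda)n)^{1/3}$.

\subsection{Main results}

We write $a_n\lessapprox b_n$ if $a_n\le(\log n)^Cb_n$ for some $C$ and all large $n$, and $a_n\approx b_n$ if this holds in both directions. Constants may depend on the weight law and on $s$.

\begin{theorem}\label{main1}
Assume \eqref{A1} and \eqref{A2}.
\begin{enumerate}[{\rm(i)}]
\item For Lebesgue-almost every $s>0$,
\[
\Var T_n\gtrapprox n^{2/3},\qquad ng(s)-\E T_n\gtrapprox n^{1/3},\qquad \TF_n\gtrapprox n^{2/3}.
\]
\item Every interval on which $g$ is not affine contains a direction $s$ for which
\begin{equation}\label{kpz}
\Var T_n\approx n^{2/3},\qquad ng(s)-\E T_n\approx n^{1/3},\qquad \TF_n\approx n^{2/3}.
\end{equation}
\item The estimates \eqref{kpz} hold in every direction in which $g''(s)$ exists and is nonzero.
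\end{enumerate}
\end{theorem}

By \eqref{martin}, part (ii) gives infinitely many directions with $\chi=1/3$ and $\xi=2/3$ for each weight law in our class. In particular, if the exponents do not depend on the direction, then they have the KPZ values.

Theorem \ref{main1} follows from a result that holds in every direction.

\begin{theorem}\label{main2}
Assume \eqref{A1} and \eqref{A2}, and let $(\lambda,s)$ be any dual pair. Then
\begin{equation}\label{relation}
\Var T_n\approx\big(ng(s)-\E T_n\big)^2\approx\TF_n\approx\sigma_n^2 .
\end{equation}
Moreover, for each $\delta\in(0,1)$ there are $c,C>0$ such that for all large $n$,
\begin{equation}\label{upper}
\P\Big(|T_n-ng(s)|\le(\log n)^C\sigma_n\ \text{ and }\ \max_{r\le n}|\Gamma_r-rs|\le(\log n)^C\sigma_n^2\Big)\ge1-e^{-c(\log n)^2},
\end{equation}
and at every level $n^\delta\le r\le n/2$,
\begin{equation}\label{level}
\E|\Gamma_r-rs|\ge(\log n)^{-C}\sigma_r^2 .
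\end{equation}
\end{theorem}

\begin{remark}
The estimate \eqref{relation} contains the planar scaling relation $\xi=2\chi$, with no assumption that the exponents exist. The bound on the geodesic in \eqref{upper} uses only \eqref{A1} and $\Var\omega>0$, so it also covers bounded weights.
\end{remark}

\begin{remark}
We do not prove \eqref{kpz} unconditionally in a prescribed direction such as the diagonal. By Theorem \ref{main2}, that problem is now equivalent to a statement about the deterministic function $H$. In an arbitrary direction we show only that $n^{1/4}\lessapprox\sigma_n\le C\sqrt n$. The powers of $\log n$ are not optimized, and we do not treat positive temperature.
\end{remark}

Section \ref{prelim} collects preliminary facts. Section \ref{diff} contains the main new step, which shows that increments of point-to-line passage times are diffusive. We prove Theorem \ref{main2} in Section \ref{pf2} and Theorem \ref{main1} in Section \ref{pf1}. The proofs of three technical lemmas are postponed to Section \ref{lemmas}.

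\subsection{Contribution to the related literature}

For exponential and geometric weights, the exponent $1/3$ is due to Johansson \cite{Joh1}, who obtained the exponent $2/3$ for Poissonian last-passage percolation in \cite{Joh2}. Bal\'azs, Cator and Sepp\"al\"ainen \cite{BCS} developed the coupling method for exponential weights. Tails of the transversal fluctuation in solvable models were studied in \cite{Shen,AB,DDV}. For general weights much less is known, and most of the work concerns first-passage percolation (FPP).
\begin{itemize}
\item \textbf{Upper bounds.} Variance bounds of order $n/\log n$ go back to \cite{BKS} for FPP and to \cite{Graham} for last-passage percolation. Newman and Piza \cite{NP} proved $\xi\le3/4$ in directions of curvature. A power saving in the variance was obtained for rotationally invariant FPP in \cite{BSS}; see also \cite{ABR}.
\item \textbf{Lower bounds.} For planar FPP, \cite{NP} gives $\chi\ge1/8$ in directions of curvature, and \cite{LNP} gives $\xi\ge3/5$ for a weak point-to-line definition of $\xi$. For the corner growth model, fluctuations of order at least $\sqrt{\log n}$ were proved in \cite{BC}.
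\item \textbf{Scaling relations.} The relation $\chi=2\xi-1$ was proved for FPP in \cite{Chatterjee,AD}, assuming that the exponents exist in a strong sense. The relation $\xi=2\chi$ expresses the prediction that increments are diffusive \cite{HHF}. Alevy and Krishnan \cite{AK} approached it through negative correlation of Busemann increments, and verified this for one adjacent pair for certain weights. Bates and Shen \cite{BS} discuss this program and prove negative association for exponential weights. We obtain diffusive bounds from both sides without determining the sign of these correlations.
\item \textbf{Shape function.} Differentiability of $g$ was recently proved in \cite{JRS}, under weaker assumptions than ours, by adapting the FPP argument of \cite{OpenAI}. We do not use these results. Strict concavity is announced in \cite{JRS}, and it would make the directions in Theorem \ref{main1}(ii) dense in $(0,\infty)$.
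\end{itemize}

The identity in Section \ref{diff} was motivated by the work of Gu and Quastel \cite{GQ} on the KPZ equation. They treat a spatial derivative of the height by Gaussian integration by parts, and show that two polymer paths contribute nothing after they meet. Our model has neither Gaussian noise nor continuous translations. We replace them by deleting a half-column of the lattice and moving its endpoint around a small loop.

Several other steps adapt known ideas. These are the comparison of two parallel tubes \cite{Chatterjee}, the control of a mean by concatenation \cite{Alexander}, the comparison of increments by path crossing \cite{BCS,CP}, and the variance lower bound of \cite{NP}. The iteration over scales in Lemma \ref{unit} is in the spirit of \cite{DEP}.

\section{Preliminaries}\label{prelim}

This section fixes conventions, introduces the point-to-line model, and records the consequences of planarity that we need.

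\subsection{Conventions}

Unless stated otherwise, all tilts lie in a fixed compact interval $\Lambda\subset(m,\infty)$. The constants $c,C$ may depend on $\Lambda$ and on the weight law, and may change from line to line.

We use a large parameter $N$ and put $\ell=\log N$. When $N$ is not specified, $N=n$. We write $a\lessapprox b$ for $a\le\ell^Cb$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability at most $Ce^{-c\ell^2}$.

Replacing $N$ by a fixed power of $N$ changes only the constants. Thus an estimate stated for sizes up to $N$ can be used for sizes up to a fixed power of $N$, and simultaneously for polynomially many translates. A random variable whose $L^4$ norm is polynomial in $N$ receives a contribution $O(e^{-c\ell^2})$ to its first two moments from the complement of such an event. By Lemma \ref{apriori}(a), this applies to all our passage times.

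\subsection{Point-to-line passage times}

The \emph{tilted weight} of a path is the sum of its weights minus $\lambda$ times the number of its horizontal steps. Define
\[
F_n^\lambda(a)=\max_{y\ge a}\{G_n(a,y)-\lambda(y-a)\},\qquad F_n^\lambda=F_n^\lambda(0),\qquad B_n^\lambda(x)=F_n^\lambda(x)-F_n^\lambda(0).
\]
Then $F_n^\lambda\ge0$ and $\E B_n^\lambda(x)=0$, and $B_n^\lambda(x)\le\lambda x$ for $x\ge0$. A maximizing path is a \emph{$(\lambda,n)$-geodesic}. It starts at $(0,1)$ unless we say otherwise, and $X_r$ denotes the last column it visits in row $r$.

\begin{lemma}\label{apriori}
Fix $\lambda_*>m$. The following hold uniformly in $\lambda\ge\lambda_*$.
\begin{enumerate}[{\rm(a)}]
\item For $y,t\ge Cn$, we have $\P\big(G_n(y)\ge\frac12(m+\lambda_*)y\big)\le e^{-cy}$ and $\P(F_n^\lambda>t)\le Ce^{-ct}$.
\item For $n\le N$, w.o.p.\ $|F_n^\lambda-nH(\lambda)|\le\ell^5\sqrt n$.
\end{enumerate}
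\end{lemma}

\begin{lemma}\label{unit}
For $n\le N$, w.o.p.\ $0\le F_n^\lambda(0)-F_n^\lambda(1)+\lambda\le\ell^C$.
\end{lemma}

Concentration localizes geodesics as follows. Cut a $(\lambda,k)$-geodesic where it leaves row $r$. The upper piece is optimal for a translate of $F_{k-r}^\lambda$, and the lower piece competes for $F_r^{\lambda'}$. If these two values and $F_k^\lambda$ are within $\sigma$ of $(k-r)H(\lambda)$, $rH(\lambda')$ and $kH(\lambda)$ respectively, then
\begin{equation}\label{localize}
(\lambda-\lambda')X_r\le r\big(H(\lambda')-H(\lambda)\big)+3\sigma .
\end{equation}

\subsection{Planar monotonicity}

Exchanging the tails of two paths at a common vertex gives
\begin{equation}\label{cross}
G_n(a',y)-G_n(a,y)\le G_n(a',y')-G_n(a,y')\qquad\text{for }a\le a'\le y\le y'.
\end{equation}
Let $U(a)=\max_y\{G_n(a,y)+\psi(y)\}$, and define $U'$ in the same way from another function $\psi'$. By \eqref{cross}, if $a\le a'$ and some maximizer for $U(a')$ is at most some maximizer for $U'(a)$, then
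\begin{equation}\label{compare}
U(a')-U(a)\le U'(a')-U'(a).
\end{equation}
This applies to $U(a)=G_n(a,y)$. It also applies to $U(a)=F_h^\lambda(a)-\lambda a$ for $h\ge n$, where a maximizer is the column in which a geodesic leaves row $n$.

By \eqref{cross}, unique maximizers are nondecreasing in the starting point. For almost every $\lambda$, the derivative of $F_n^\lambda(a)-\lambda a$ in $\lambda$ is minus its unique maximizer. Hence for $x\ge0$,
\begin{equation}\label{montilt}
\lambda\mapsto B_n^\lambda(x)-\lambda x\quad\text{is nonincreasing.}
\end{equation}
Finally, rotating the lattice by $180$ degrees shows that
\begin{equation}\label{rotate}
\big(G_n(a,y)\big)_{a\le y}\overset{d}{=}\big(G_n(y-a)\big)_{a\le y}.
\end{equation}

\section{Diffusive increments}\label{diff}

\subsection{An exact identity}

Fix a tilt $\lambda$, integers $n,b\ge1$, and a convex function $\phi\in C^2(\R)$ with bounded second derivative. Let $(\zeta_y)_{y\in\Z}$ be i.i.d.\ real boundary values, independent of $\omega$, such that $|\zeta_0|$ has an exponential moment. Put $V_{n+1}(x)=\zeta_x$, and for $1\le j\le n$ put
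\[
V_j(x)=\max_{y\ge x}\{G_{(x,j),(y,n)}-\lambda(y-x)+\zeta_y\},\qquad B(x)=V_1(x)-V_1(0).
\]
These values satisfy
\begin{equation}\label{rec}
V_j(x)=\omega_{x,j}+\max\{V_{j+1}(x),\,V_j(x+1)-\lambda\}.
\end{equation}
For $\tau\in\{0,1\}$ and $\mu\ge0$, let
\[
W_j(x)=V_j(x+\tau)-\mu .
\]
Then $W$ satisfies \eqref{rec} with the weights $\omega_{x+\tau,j}$. We will glue $V$ on the left of a site to $W$ on its right. When $\tau=1$, this deletes a half-column of the lattice. When $\tau=0$, it charges a toll $\mu$ to the paths that pass on the right.

A sequence $U$ on row $j$ determines a point $(f,\tilde f)\in\R^2$. Here $f$ is the maximum, over paths from $(0,1)$, of the tilted weight collected in rows $1,\dots,j-1$ plus $U(x)$, where $x$ is the column in which the path enters row $j$. The value $\tilde f$ is defined in the same way from $(b,1)$. For $j=1$ this means $(f,\tilde f)=(U(0),U(b))$. All line integrals below are integrals of the form
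\[
\alpha=-\phi'(\tilde f-f)\,d\tilde f,\qquad\text{for which}\qquad d\alpha=\phi''(\tilde f-f)\,df\wedge d\tilde f .
\]
For $1\le j\le n+1$ and $y\ge0$, take $U=V_j$ to the left of $y$ and $U=W_j$ to the right of $y$, and move $U(y)$ from $W_j(y)$ to $V_j(y)$. Let $\cS_{j,y}$ be the integral of $\alpha$ along the resulting curve.

For $j\le n$ we place this curve in a two-parameter family. Define
\[
U^{p,q}(x)=\begin{cases}
W_j(x), & x>y,\\
q, & x=y,\\
\omega_{x,j}+\max\{V_{j+1}(x),\,p-\lambda\}, & x=y-1,\\
\omega_{x,j}+\max\{V_{j+1}(x),\,U^{p,q}(x+1)-\lambda\}, & x<y-1.
\end{cases}
\]
Thus $p$ is the reward for entering $(y,j)$ from the left, and $q$ is the reward for entering it from below. The corresponding point $\Phi_{j,y}(p,q)=(f,\tilde f)$ is given by
\[
f=\max\{a_0,\,a_1+p,\,a_2+q\},\qquad \tilde f=\max\{\tilde a_0,\,\tilde a_1+p,\,\tilde a_2+q\}.
\]
Here $a_1$ and $a_2$ are the best tilted weights, not counting $\omega_{y,j}$, of paths from $(0,1)$ that enter $(y,j)$ from the left and from below. The number $a_0$ is the best value of a path that avoids $(y,j)$. Such a path is completed by $V_{j+1}$ if it passes on the left and by $W_j$ if it passes on the right. Empty maxima are $-\infty$. Only $a_0$ and $\tilde a_0$ depend on $(\tau,\mu)$, and none of the six numbers depends on $\omega_{y,j}$.

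The set of rewards for which the two optimal paths merge at $(y,j)$ is
\[
\cM_{j,y}=\big\{(p,q):\ a_1+p>\max(a_0,a_2+q),\ \ \tilde a_2+q>\max(\tilde a_0,\tilde a_1+p)\big\}.
\]
Put $v=V_j(y)$ and $w=W_j(y)$, and let $\cT_{j,y}$ be the triangle with vertices $(w,w)$, $(v,w)$, $(v,v)$. Define
\begin{equation}\label{area}
\cA_{j,y}=\iint_{\cT_{j,y}\cap\cM_{j,y}}\phi''(\tilde a_2+q-a_1-p)\,dp\,dq\ \ge0 .
\end{equation}
We add the superscript $\tau,\mu$ when needed.

\begin{proposition}\label{identity}
We have
\begin{equation}\label{id}
\E\big[\phi(B(b+\tau)-\mu)-\phi(B(b))\big]=\sum_{j=1}^n\sum_{y\ge0}\E\cA_{j,y}+\sum_{y\ge0}\E\cS_{n+1,y}.
\end{equation}
When $\tau=0$, the identity holds almost surely without the expectations.
\end{proposition}

The proof uses two more values,
\[
w'=\omega_{y,j}+\max\{W_{j+1}(y),W_j(y+1)-\lambda\},\qquad
w''=\omega_{y,j}+\max\{V_{j+1}(y),W_j(y+1)-\lambda\}.
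\]
The next lemma justifies the infinite sums. Its constants may depend on $\mu$ and on the law of $\zeta$.

\begin{lemma}\label{summable}
Let $M=\max(|v|,|w|,|w'|,|w''|)$. The moments of $M$, and of the maximum of $|\Phi_{j,y}|$ on $[-M,M]^2$, grow at most polynomially in $n+b+y$. For $y\ge C(n+b)$, outside an event of probability $Ce^{-cy}$, the map $\Phi_{j,y}$ is constant on $[-M,M]^2$ and $\cS_{n+1,y}=0$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{identity}]
Fix $j\le n$ and $y\ge0$. A path from $(0,1)$ to $(y,j-1)$ must meet a path from $(b,1)$ to $(y-1,j)$. Hence $a_1+\tilde a_2\ge a_2+\tilde a_1$. It is therefore impossible that $f$ strictly prefers $q$ while $\tilde f$ strictly prefers $p$. So the Jacobian determinant of the continuous, piecewise affine map $\Phi_{j,y}$ equals the indicator of $\cM_{j,y}$ almost everywhere.

The loop $(w,w)\to(v,w)\to(v,v)\to(w,w)$ is counterclockwise whether $v>w$ or $v<w$. By Green's theorem, the integral of $\alpha$ along its image is $\cA_{j,y}$. Call the integral along the first side $\cC_y$. The integral along the second side is $\cS_{j,y}$. We split the integral along the diagonal $p=q=t$, from $t=w$ to $t=v$, into three parts.

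\emph{From $w$ to $w'$.} Call this part $\cR_y$. The expression for $w$ given by \eqref{rec} differs from $w'$ only in having $\omega_{y+\tau,j}$ in place of $\omega_{y,j}$. If $\tau=0$, then $\cR_y=0$. If $\tau=1$, neither $\Phi_{j,y}$ nor the maximum in the definition of $w'$ depends on these two weights. Exchanging them changes the sign of $\cR_y$, so $\E\cR_y=0$.

\emph{From $w'$ to $w''$.} Call this part $\cS'_{j+1,y}$. Write $t=\omega_{y,j}+\max\{u,W_j(y+1)-\lambda\}$, where $u$ moves from $W_{j+1}(y)$ to $V_{j+1}(y)$. Then $U^{t,t}$ is obtained from the sequence on row $j+1$ that defines $\cS_{j+1,y}$ by passing through one row with weights
\[
\dots,\ \omega_{y-1,j},\ \omega_{y,j},\ \omega_{y+1+\tau,j},\ \omega_{y+2+\tau,j},\ \dots
\]
These weights are i.i.d.\ and independent of the other rows and of $\zeta$. Thus $\cS'_{j+1,y}$ has the law of $\cS_{j+1,y}$, and the two are equal when $\tau=0$.

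\emph{From $w''$ to $v$.} Write $t=\omega_{y,j}+\max\{V_{j+1}(y),u-\lambda\}$, where $u$ moves from $W_j(y+1)$ to $V_j(y+1)$. Then $U^{t,t}$ is exactly the sequence $U^{u,W_j(y+1)}$ of the family attached to $(y+1,j)$. So this part equals $\cC_{y+1}$.

We have shown that
\[
\cS_{j,y}=\cA_{j,y}+\cS'_{j+1,y}+\cR_y+\cC_{y+1}-\cC_y .
\]
No path enters column $0$ from the left, so $\cC_0=0$. Take expectations, sum over $y$ using Lemma \ref{summable}, and then sum over $j$. On row $1$, the value $\tilde f$ moves only when $y=b$, and then $f=V_1(0)$. Hence
\[
\sum_y\cS_{1,y}=\phi\big(W_1(b)-V_1(0)\big)-\phi\big(V_1(b)-V_1(0)\big),
\]
which gives \eqref{id}. When $\tau=0$, no expectation was needed, and almost surely only finitely many terms are nonzero.
\end{proof}

The case $\tau=1$ measures how the increments grow. The case $\tau=0$ counts merging sites, and its total is known. Both diffusive bounds will come from comparing the two cases site by site.

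\subsection{The upper bound}

\begin{proposition}\label{holder}
For $n\le N$ and $|x|\le N$, w.o.p.\ $|B_n^\lambda(x)|\lessapprox\sqrt{|x|}$.
\end{proposition}

\begin{proof}
By translation we may assume $x\ge1$. Take $\zeta\equiv0$, so that $B=B_n^\lambda$, and let $1\le b\le x$. Put $\phi''_\mu(t)=\sup_{|t'-t|\le\mu}\phi''(t')$.

For either value of $\tau$, the sum $\sum_y\cS_{n+1,y}$ is the integral of $\alpha$ as the boundary values are raised from $-\mu$ to $0$, one at a time. Along this curve $f$ and $\tilde f$ each increase by $\mu$, ending at $V_1(0)$ and $V_1(b)$. So $|\tilde f-f-B(b)|\le\mu$ throughout, and
\begin{equation}\label{top}
\Big|\sum_y\cS_{n+1,y}+\mu\phi'(B(b))\Big|\le\mu^2\phi''_\mu(B(b)).
\end{equation}
The almost sure identity and Taylor's formula now give
\begin{equation}\label{count}
\sum_{j,y}\cA^{0,\mu}_{j,y}\le2\mu^2\phi''_\mu(B(b)).
\end{equation}

Let $K=\ell^C\ge\lambda$ and $R=N^2$. By Lemmas \ref{apriori} and \ref{unit}, the following event $\mathcal G$ holds w.o.p.: we have $0\le V_j(y)-V_j(y+1)+\lambda\le K$ for all $j\le n$ and $0\le y\le R$, and every path from $(0,1)$ or $(b,1)$ to row $n$ that ends beyond column $R$ has negative tilted weight. We claim that on $\mathcal G$,
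\begin{equation}\label{dominate}
\cA^{1,\lambda}_{j,y}\le\cA^{0,K}_{j,y}\qquad\text{for }j\le n,\ y\le R.
\end{equation}
The first condition gives $\cT^{1,\lambda}_{j,y}\subset\cT^{0,K}_{j,y}$. Take $(p,q)\in\cT^{1,\lambda}_{j,y}\cap\cM^{1,\lambda}_{j,y}$. Vertical paths show that $f,\tilde f\ge-\lambda$ at this point. Changing $(\tau,\mu)$ from $(1,\lambda)$ to $(0,K)$ affects only paths that enter row $j$ in a column $y'>y$. If $y'\le R$, their values do not increase, because $V_j(y')-K\le V_j(y'+1)-\lambda$. If $y'>R$, their new values are less than $-K\le-\lambda$. Thus $(p,q)\in\cM^{0,K}_{j,y}$, which proves \eqref{dominate}.

Outside $\mathcal G$, and for $y>R$, use $\cA_{j,y}\le\|\phi''\|_\infty(v-w)^2$ and Lemma \ref{summable}. These terms contribute at most $C\|\phi''\|_\infty e^{-c_1\ell^2}$ in expectation, for a small $c_1>0$. Combine \eqref{id} for $(\tau,\mu)=(1,\lambda)$ with \eqref{top}--\eqref{dominate} and the inequality $\phi(t)-\lambda\phi'(t)\le\phi(t-\lambda)$. With $u_b=\E\phi(B(b)-\lambda)$, the result is
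\[
u_{b+1}\le u_b+3K^2\,\E\phi''_K(B(b))+C\|\phi''\|_\infty e^{-c_1\ell^2}.
\]
Let $\theta=1/(K\sqrt x)$, and choose $\phi(0)=1$, $\phi'(0)=0$ and
\[
\phi''(t)=\theta^2\cosh\big(\min\{\theta|t|,\,c_1\ell^2/2\}\big).
\]
Then $\phi''\le\theta^2\phi$ and $\log\phi''$ is $\theta$-Lipschitz, so $\phi''_K(t)\le e^2\theta^2\phi(t-\lambda)$. Therefore
\[
u_{b+1}\le(1+3e^2/x)\,u_b+Ce^{-c_1\ell^2/2}.
\]
Since $|B(1)-\lambda|\le K$ on $\mathcal G$, we have $u_1\le C$ if $c_1$ is small. Hence $u_x\le C$. By Markov's inequality, w.o.p.\ $|B(x)-\lambda|\le c_1\ell^2K\sqrt x/2$.
\end{proof}

This bound passes to point-to-point values through planarity.

\begin{lemma}\label{support}
Let $n\le N$ and $0\le y_0\le N$. Suppose that w.o.p.\ some $(\lambda,n)$-geodesic has $X_n\ge y_0$. Then w.o.p., for all $0\le y\le y_0$,
\[
G_n(y)\le G_n(y_0)+\lambda(y-y_0)+\ell^C\sqrt{|y-y_0|}.
\]
For the same $y$, we have $\E G_n(y)\le\E G_n(y_0)+\lambda(y-y_0)+1$. If instead w.o.p.\ some $(\lambda,n)$-geodesic has $X_n\le y_0$, both conclusions hold for $y_0\le y\le N$.
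\end{lemma}

\begin{proof}
By \eqref{compare}, w.o.p.\ $G_n(a,y_0)-G_n(0,y_0)\le B_n^\lambda(a)-\lambda a$. This holds for $0\le a\le y_0$ in the first case and for $a\le0$ in the second. Apply Proposition \ref{holder}, or use $\E B_n^\lambda(a)=0$, and then apply \eqref{rotate}.
\end{proof}

\subsection{The lower bound}

For the lower bound we need the two geodesics to merge with positive probability. We arrange this by allowing only a sparse set of endpoints.

\begin{proposition}\label{lower}
Let $x\ge2$. Let the $\zeta_y$ be i.i.d., equal to $-\infty$ with probability $1-\frac1{2x}$ and otherwise exponential with mean $1$. Then for every $n$,
\[
\E|B(x)|\ge c\sqrt x,
\]
where $c$ does not depend on $n$ or $x$.
\end{proposition}

\begin{proof}
We first work with the boundary values $\max(\zeta_y,-L)$, to which Proposition \ref{identity} applies. For $(\tau,\mu)=(1,0)$, exchanging $\zeta_y$ and $\zeta_{y+1}$ changes the sign of $\cS_{n+1,y}$. Therefore
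\begin{equation}\label{growth}
\E\phi(B(b+1))-\E\phi(B(b))=\sum_{j,y}\E\cA^{1,0}_{j,y}.
\end{equation}

\emph{Step 1: comparison at one site.} We show that $\E\cA^{1,0}_{j,y}\ge c\,\E\cA^{0,1}_{j,y}$. Condition on everything except $t=\omega_{y,j}$, and regard both quantities as functions of $t\ge0$. We drop the indices $j,y$. Raising $t$ by $u$ raises $v$ by $u$, and so it translates $\cT^{0,1}=\{v-1\le q\le p\le v\}$ by $(u,u)$. This translation preserves the integrand in \eqref{area} and maps $\cM^{0,1}$ into itself. Hence $\cA^{0,1}(t)$ is nondecreasing.

Now take $u=\lambda+1$. Since the weights are nonnegative, \eqref{rec} gives $V_j(y'+1)\le V_j(y')+\lambda$ for all $y'$. For $y'>y$, this shows that $a_0$ and $\tilde a_0$ increase by at most $u$ when $(\tau,\mu)$ changes from $(0,1)$ to $(1,0)$. So $\cM^{0,1}+(u,u)\subset\cM^{1,0}$. For $y'=y$, it shows that $\cT^{0,1}(t)+(u,u)\subset\cT^{1,0}(t+u)$. Thus
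\[
\cA^{1,0}(t+u)\ge\cA^{0,1}(t).
\]
By \eqref{A2}, $\P(\omega-u\in I)\ge c\,\P(\omega\in I)$ for every half-line $I\subset[0,\infty)$. Applying this to the superlevel sets of $\cA^{0,1}$ proves the claim.

\emph{Step 2: the total for $(\tau,\mu)=(0,1)$.} Let $\mathcal E_b$ be the event that a single endpoint is optimal for both $V_1(0)$ and $V_1(b)$, and beats every other endpoint by at least $1$ in both problems. On $\mathcal E_b$, this endpoint stays optimal while the boundary values are raised by $1$ to their final values. So $\tilde f-f=B(b)$ along that curve, and $\sum_y\cS_{n+1,y}=-\phi'(B(b))$. The almost sure identity gives
\[
\sum_{j,y}\cA^{0,1}_{j,y}=\phi(B(b)-1)-\phi(B(b))+\phi'(B(b))\qquad\text{on }\mathcal E_b .
\]
With \eqref{growth} and Step 1, this yields
\begin{equation}\label{step}
\E\phi(B(b+1))-\E\phi(B(b))\ge c\,\E\Big[\mathbf 1_{\mathcal E_b}\min_{0\le t\le1}\phi''(B(b)-t)\Big].
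\end{equation}
Let $L\to\infty$ with $n$ fixed. The values $V_1(0)$, $V_1(b)$, $V_1(b+1)$ and the indicator of $\mathcal E_b$ are eventually constant. Each value is at least $-\lambda$ times a geometric variable, namely the distance to the next column with finite $\zeta_y$. By dominated convergence, \eqref{step} holds for $\zeta$ itself.

\emph{Step 3: the probability of $\mathcal E_b$.} The optimal endpoint $Y(a)$ for $V_1(a)$ is almost surely unique, and so it is nondecreasing in $a$. By translation invariance,
\[
\P\big(Y(0)\ne Y(1)\big)=\sum_a\P\big(Y(a)=0\ne Y(a+1)\big)\le\P(\zeta_0>-\infty)=\tfrac1{2x}.
\]
Thus $\P(Y(0)=Y(b))\ge1/2$ for $b\le x$. Given all other variables, the event $Y(0)=Y(b)=y$ says that $\zeta_y$ exceeds some threshold. On this event it exceeds the threshold by $1$ with conditional probability at least $e^{-1}$. Hence $\P(\mathcal E_b)\ge1/6$.

\emph{Step 4: conclusion.} Approximating $|t|$ by smooth convex functions in \eqref{step} shows that $\E|B(b)|$ is nondecreasing in $b$. Let $R=12\E|B(x)|+1$. Then $\P(|B(b)|>R)\le1/12$ for $b\le x$. Choose $\phi$ with $\phi(0)=\phi'(0)=0$ and $\mathbf 1_{[-R-1,R+1]}\le\phi''\le\mathbf 1_{[-R-2,R+2]}$. Summing \eqref{step} over $1\le b<x$ gives
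\[
(R+2)\,\E|B(x)|\ge\E\phi(B(x))\ge c(x-1)/12 .
\]
This proves the proposition.
\end{proof}

The sparse boundary does not change the law of large numbers. For small $\kappa>0$, we have
\[
F_n^\lambda-\lambda D\le V_1(0)\le F_n^{\lambda-\kappa}+\sup_{y\ge0}(\zeta_y-\kappa y),
\]
where the geometric variable $D$ is the distance from the end of the rightmost $(\lambda,n)$-geodesic to the next allowed column. Hence
\begin{equation}\label{lln}
V_1(0)/n\to H(\lambda)\qquad\text{in }L^1\text{ as }n\to\infty .
\end{equation}

We deduce a lower bound on the gap between the mean passage time and a tangent of the shape function. Put
\[
\Psi_n^\lambda(y)=nH(\lambda)+\lambda y-\E G_n(y).
\]

\begin{lemma}\label{gap}
For all $n\ge1$, $y\ge0$ and $x\ge2$, we have $\Psi_n^\lambda(y)+\Psi_n^\lambda(y+x)\ge c\sqrt x-2$.
\end{lemma}

\begin{proof}
Use the boundary of Proposition \ref{lower}, and let $e_h$ be the mean of $V_1(0)$ when there are $h$ rows. By \eqref{lln}, there is $h$ with $e_{n+h}-e_h\le nH(\lambda)+1$. In the model with $n+h$ rows, the variable
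\[
Z(y)=V_1(0)-G_n(y)+\lambda y-V_{n+1}(y)
\]
is nonnegative and has mean at most $\Psi_n^\lambda(y)+1$. The difference $Z(y)-Z(y+x)$ is the sum of $B'=V_{n+1}(y+x)-V_{n+1}(y)$ and a function of the first $n$ rows, which is independent of $B'$. Since $\E B'=0$, we have $\E|B'+t|\ge\frac12\E|B'|$ for every real $t$. Therefore $\E Z(y)+\E Z(y+x)\ge\frac12\E|B'|\ge c\sqrt x$.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{pf2}

Let $\vs(\lambda)=-H'(\lambda+)$. This is a nonincreasing function, and $(\lambda,\vs(\lambda))$ is a dual pair. For any dual pair $(\lambda,s)$, put
\[
d_+(\eps)=\vs(\lambda-\eps)-s,\qquad d_-(\eps)=s-\vs(\lambda+\eps),\qquad d=d_++d_- .
\]
These functions are nonnegative and nondecreasing, and $\Delta_\eps H(\lambda)=\int_0^\eps d(t)\,dt$. By \eqref{sigma}, $\sigma_n^2/n$ is the average of $d$ over $[0,1/\sigma_n]$. Hence $\sigma_n$ is nondecreasing, $\sigma_n^2/n$ is nonincreasing, and
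\begin{equation}\label{dsigma}
\tfrac12\,n\,d\big(\tfrac1{2\sigma_n}\big)\le\sigma_n^2\le n\,d\big(\tfrac1{\sigma_n}\big).
\end{equation}

\subsection{Upper bounds for the point-to-line model}

\begin{proposition}\label{ptl}
Let $(\lambda,s)$ be a dual pair, $k\le n\le N$, $N^{-1}\le\eps\le1$ and $\lambda\pm\eps\in\Lambda$. Put $\sigma=\sqrt{n\,d(\eps)}+1/\eps$. Then w.o.p.\ $|F_k^\lambda-kH(\lambda)|\lessapprox\sigma$, and every $(\lambda,k)$-geodesic satisfies $\max_{r\le k}|X_r-rs|\lessapprox\sigma^2$.
\end{proposition}

\begin{proof}
Concentration confines geodesics to a tube, and Proposition \ref{holder} turns this into better concentration. We iterate. Let $u_0=N$, $u_{i+1}=\ell^{C_1}\sqrt{u_i}$ and $p_i=N^{4i}p_0$. Here $C_1$ is large, and $p_0=Ce^{-c\ell^2}$ bounds the failure probabilities of the earlier estimates used below. We prove by induction on $i\le\lceil\log_2\ell\rceil$ that
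\begin{equation}\label{ind}
\P\big(|F_k^{\lambda'}-kH(\lambda')|>u_i\sigma\big)\le p_i\qquad\text{for all }k\le n\text{ and }|\lambda'-\lambda|\le\eps(1-i/\ell).
\end{equation}
The case $i=0$ follows from Lemma \ref{apriori}. Assume \eqref{ind} for $i$, and let $|\lambda'-\lambda|\le\eps(1-(i+1)/\ell)$.

\emph{Localization.} Apply \eqref{ind} to the tilts $\lambda'$ and $\lambda'\pm\eps/\ell$, to all heights up to $n$, and to all starting points in $[0,CN]\times[1,n]$. By Lemma \ref{apriori}(a), the geodesics from $(0,1)$ stay in this box. Every chord slope of $-H$ on $[\lambda-\eps,\lambda+\eps]$ is within $d(\eps)$ of $s$. By \eqref{localize}, outside an event of probability $CN^3p_i$, every $(\lambda',k)$-geodesic satisfies
\begin{equation}\label{tube}
\max_{r\le k}|X_r-rs|\le n\,d(\eps)+3u_i\sigma\ell/\eps\le w:=4\ell u_i\sigma^2 .
\end{equation}

\emph{Concentration.} Let $F'$ be the best tilted weight among paths from $(0,1)$ to row $k$ with $\max_r|X_r-rs|\le w$. Let $F''$ be its translate by $x_0=\lceil2w+s\rceil+1$ columns. These two values use disjoint sets of weights, so they are i.i.d. Outside an event of probability $CN^3p_i$, they equal $F_k^{\lambda'}(0)$ and $F_k^{\lambda'}(x_0)$, and by Proposition \ref{holder} they differ by at most $t=\ell^C\sqrt w$. If $M$ is a median of $F'$, then $\P(|F'-M|>t)\le2\P(|F'-F''|>t)$. Hence
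\[
\P\big(|F_k^{\lambda'}-M|>t\big)\le CN^3p_i\le p_{i+1}.
\]

\emph{Centering.} Let $Q=N^2$. With probability close to one, all translates of $F_k^{\lambda'}$ that start in $[0,N^4]\times[1,Qk]$ are within $t$ of $M$. Cutting a $(\lambda',Qk)$-geodesic into $Q$ pieces gives $F_{Qk}^{\lambda'}\le Q(M+t)$. Concatenating $Q$ geodesics of height $k$ gives $F_{Qk}^{\lambda'}\ge Q(M-t)$. These paths stay in the box w.o.p., by Lemma \ref{apriori}(a). On the other hand, Lemma \ref{apriori}(b) gives $|F_{Qk}^{\lambda'}-QkH(\lambda')|\le Q$ w.o.p. So $|M-kH(\lambda')|\le t+1$. Since $2t+1\le u_{i+1}\sigma$ for large $C_1$, the induction is complete.

For $i=\lceil\log_2\ell\rceil$, we have $u_i\le e\,\ell^{2C_1}$ and $p_i\le e^{C\ell\log\ell}p_0$. Now \eqref{ind} and \eqref{tube} give the proposition.
\end{proof}

Fix a dual pair and apply Proposition \ref{ptl} with $\eps=\min\{1,1/(2\sigma_n)\}$. By \eqref{dsigma}, w.o.p.
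\begin{equation}\label{ptlsigma}
|F_n^\lambda-nH(\lambda)|\lessapprox\sigma_n,\qquad\max_{r\le n}|X_r-rs|\lessapprox\sigma_n^2\quad\text{for every $(\lambda,n)$-geodesic.}
\end{equation}

\begin{lemma}\label{quarter}
For every $\lambda>m$, we have $\sigma_n\gtrapprox n^{1/4}$. In particular, $H$ is strictly convex.
\end{lemma}

\begin{proof}
We follow \cite{NP}. Let $\mathbf z\in\Z_{\ge0}\times[1,n]$. Given the other weights, $F_n^\lambda$ is a constant plus $\max(\omega_{\mathbf z},t)$ for some $t$, and $\mathbf z$ lies on a geodesic exactly when $\omega_{\mathbf z}\ge t$. By \eqref{A2},
\[
\Cov\big(\max(\omega,t),\omega\big)\ge\Var\max(\omega,t)\ge\P(\omega\le m)\,\P\big(\omega>\max(m,t)+1\big)\ge c\,\P(\omega\ge t).
\]
Bessel's inequality gives $\Var F_n^\lambda\ge c\sum_{\mathbf z}\P(\mathbf z\text{ lies on a geodesic})^2$. The tube in \eqref{ptlsigma} has $\lessapprox n\sigma_n^2$ sites, and over it these probabilities sum to at least $n/2$. By \eqref{ptlsigma} and the Cauchy--Schwarz inequality, $\sigma_n^2\gtrapprox\Var F_n^\lambda\gtrapprox n/\sigma_n^2$. If $H$ were affine near $\lambda$, then $\sigma_n$ would be bounded.
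\end{proof}

\subsection{Geodesics on both sides of a direction}

To study $T_n$, we need tilts close to $\lambda$ whose geodesics pass on each side of the direction $s$. This is delicate because $H$ may be irregular. In the next two lemmas, $(\lambda,s)$ is a dual pair, $n\le N$, and $\eps,\eta\in[N^{-1},1]$ satisfy $\lambda\pm2\eps,\lambda\pm2\eta\in\Lambda$. Each statement holds for either choice of signs, and the constants depend only on $\Lambda$ and the weight law.

\begin{lemma}\label{barrier}
There is a constant $A\ge1$ with the following property. Suppose that
\begin{equation}\label{heavy}
n\eta^2d_\pm(\eta)\ge\ell^A .
\end{equation}
Then there is a tilt $\lambda_\pm$ between $\lambda$ and $\lambda\mp2\eta$ such that w.o.p.\ every $(\lambda_\pm,k)$-geodesic satisfies
\begin{equation}\label{side}
\pm(X_r-rs)\ge2\eta^{-2}\qquad\text{for }n/4\le r\le k\le n .
\end{equation}
Moreover, $\Psi_n^\lambda(y)\ge c/\eta-C$ for all $y\ge0$ with $|y-ns|\le\eta^{-2}$.
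\end{lemma}

\begin{proof}
We treat the upper signs, as the other case is the same. Let $\ell^{C_2}$ be the factor in Proposition \ref{ptl} when it is used for $\eps\ge N^{-2}$. Put $Q=\lceil\ell^{C_2+3}\rceil$, $A=3C_2+7$ and $\eps'=\eta/(2Q)$. Let $D_i=d_+(\eta+2i\eps')$ for $0\le i\le Q$. Since $D_0\ge1/N$ and $D_Q\le C$, some $i<Q$ has $D_{i+1}\le(1+\ell^2/Q)D_i$.

Let $\lambda_+=\lambda-\eta-(2i+1)\eps'$, so that $\vs(\lambda_+)\ge s+D_i$. Apply Proposition \ref{ptl} at $\lambda_+$ with $\eps'$. Using \eqref{heavy}, w.o.p.
\[
|X_r-r\vs(\lambda_+)|\le2\ell^{C_2}\big(n(D_{i+1}-D_i)+4Q^2\eta^{-2}\big)\le2\ell^{C_2}\big(\ell^2/Q+4Q^2\ell^{-A}\big)nD_i\le nD_i/8 .
\]
For $r\ge n/4$, this gives $X_r-rs\ge nD_i/8\ge2\eta^{-2}$.

For $2\le x\le\eta^{-2}$, the $(\lambda_+,n)$-geodesics end at or beyond $y+x$ w.o.p. By Lemma \ref{support}, $\Psi_n^\lambda(y+x)\le\Psi_n^\lambda(y)+2\eta x+1$. Lemma \ref{gap} then gives $2\Psi_n^\lambda(y)\ge c\sqrt x-2\eta x-3$. Take $x=\fl{c'\eta^{-2}}$ with $c'$ small. If this is less than $2$, the claim is trivial, since $\Psi_n^\lambda\ge0$ by superadditivity. For the lower signs use $y-x$, which is nonnegative because \eqref{side} forces $ns\ge2\eta^{-2}$.
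\end{proof}

The next lemma says that $H$ cannot be nearly flat on one side of a tilt and strongly curved on the other.

\begin{lemma}\label{balance}
There is a constant $A'$ such that \eqref{heavy} and $n\eps^2d_\mp(\eps)\le1$ together imply $\eps\le\ell^{A'}\eta$.
\end{lemma}

\begin{proof}
Take the upper signs, and put $\lambda_1=\lambda+\eps/2$. Apply Proposition \ref{ptl} at $\lambda_1$ with $\eps/4$. Since $n\,d_-(\eps)\le\eps^{-2}$, w.o.p.\ $F_n^{\lambda_1}\ge nH(\lambda_1)-\ell^C/\eps$, and the endpoint $X$ of a $(\lambda_1,n)$-geodesic satisfies $|X-ns|\le w:=\ell^C\eps^{-2}$. We may assume that $w+1\le\eta^{-2}$, since otherwise the conclusion holds. In particular, $\eta\le\eps$.

Let $y_0=\lceil ns+w\rceil$. Apply Lemma \ref{support} with the tilt $\lambda_+$ of Lemma \ref{barrier} and with $y=X\le y_0$. Since $G_n(X)=F_n^{\lambda_1}+\lambda_1X$, w.o.p.
\begin{align*}
G_n(y_0)-\lambda y_0&\ge F_n^{\lambda_1}+(\lambda_1-\lambda)X+(\lambda_+-\lambda)(y_0-X)-\ell^C\sqrt w\\
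&\ge n\big(H(\lambda_1)+(\lambda_1-\lambda)s\big)-\ell^C/\eps\ \ge\ nH(\lambda)-\ell^C/\eps .
\end{align*}
Thus $\Psi_n^\lambda(y_0)\lessapprox1/\eps$. Lemma \ref{barrier} gives $\Psi_n^\lambda(y_0)\ge c/\eta-C$, and so $\eps\lessapprox\eta$. For the lower signs, use $\lambda_1=\lambda-\eps/2$ and $y_0=\fl{ns-w}$.
\end{proof}

From now on in this section, the dual pair $(\lambda,s)$ is fixed and $N=n$ is large. By \eqref{dsigma}, \eqref{heavy} holds with $\eta=\ell^A/\sigma_n$ for at least one sign. By Lemma \ref{balance}, $\eps=\ell^{A'+1}\eta$ satisfies $n\eps^2d_\mp(\eps)>1$ for the other sign. It follows that \eqref{heavy} holds for \emph{both} signs with
\[
\eta_n=(\log n)^{2A+A'+1}/\sigma_n .
\]
These parameters are admissible because $\eta_n\to0$ by Lemma \ref{quarter}. Let $\lambda_\pm$ be the corresponding tilts from Lemma \ref{barrier}. If $|y_0-ns|\le\eta_n^{-2}$, then Lemma \ref{support} applies on both sides of $y_0$. So w.o.p., for all $y\ge0$ up to any fixed power of $n$,
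\begin{equation}\label{profile}
G_n(y)-G_n(y_0)-\lambda(y-y_0)\lessapprox\frac{|y-y_0|}{\sigma_n}+\sqrt{|y-y_0|}.
\end{equation}

We can now transfer the diffusive lower bound to point-to-point values.

\begin{lemma}\label{incr}
\begin{enumerate}[{\rm(a)}]
\item If $1\le x\le\eta_n^{-2}$, $|y-ns|\le\eta_n^{-2}$ and $n/4\le k\le n$, then
\[
\E\big|G_n(x,y)-G_n(0,y)+\lambda x-B_k^\lambda(x)\big|\le C\eta_nx .
\]
\item There is $C$ such that $\E B_n^\lambda(x)^+\ge c\sqrt x$ for $2\le x\le(\log n)^{-C}\sigma_n^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Write $D=G_n(x,y)-G_n(0,y)$ and $D_k^{\lambda'}=B_k^{\lambda'}(x)-\lambda'x$. By \eqref{side}, \eqref{compare} and \eqref{montilt}, w.o.p.
\[
D_n^{\lambda_-}\le D\le D_n^{\lambda_+},\qquad D_n^{\lambda_-}\le D_k^{\lambda_+},\qquad D_k^\lambda\le D_k^{\lambda_+}.
\]
The $L^1$ distance between ordered random variables is the difference of their means. Since $\E D_k^{\lambda'}=-\lambda'x$ and $|\lambda_\pm-\lambda|\le2\eta_n$, we get $\E|D-D_k^\lambda|\le C\eta_nx$.

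(b) Fix $x$ and a small $\kappa>0$. Let $B(x)$ be the increment in Proposition \ref{lower}, with $h$ rows and tilt $\lambda+\kappa$. Minus the horizontal displacement of an optimal path is a subgradient, in the tilt, of the optimal value. By \eqref{lln}, Lemma \ref{apriori}(b) and the strict convexity of $H$, the optimal path from $(x,1)$ in this model ends to the left of every $(\lambda,h)$-geodesic, with probability tending to one as $h\to\infty$. On that event \eqref{compare} gives $B(x)\le B_h^\lambda(x)+\kappa x$. Also $B(x)\le(\lambda+\kappa)x$ always, and $\E B(x)^+=\frac12\E|B(x)|$. Letting $h\to\infty$ and then $\kappa\to0$, we obtain
\[
\liminf_{h\to\infty}\E B_h^\lambda(x)^+\ge c\sqrt x .
\]
Let $\bar\eta=\sum_{i\ge1}\eta_{2^in}$. The $O(\log n)$ terms with $2^in\le n^3$ are each $\lessapprox1/\sigma_n$. By Lemma \ref{quarter}, the others sum to at most $Cn^{-1/2}\le C'/\sigma_n$. So $\bar\eta\lessapprox1/\sigma_n$. If $x\le\bar\eta^{-2}$, then two applications of (a) give $\E|B_{2h}^\lambda(x)-B_h^\lambda(x)|\le C\eta_{2h}x$ for $h=n,2n,4n,\dots$. Therefore $\E B_n^\lambda(x)^+\ge c\sqrt x-C\bar\eta x$, which proves (b).
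\end{proof}

\subsection{Completion of the proof}

\emph{Upper bounds.} Let $w\lessapprox\sigma_n^2$ be the width in \eqref{ptlsigma}, and let $x_0=\lceil w\rceil+1$. W.o.p., the $(\lambda,n)$-geodesics from $(-x_0,1)$ and $(x_0,1)$ start and end on opposite sides of the geodesic of $T_n$. If the latter makes an excursion beyond one of them, splicing in that excursion produces another $(\lambda,n)$-geodesic from the same starting point. Since \eqref{ptlsigma} holds for every geodesic, we get $\max_r|\Gamma_r-rs|\le x_0+w$.

Next, $T_n\le F_n^\lambda+\lambda ns$. In the other direction, \eqref{profile} with $y_0=\fl{ns}$ and $y=X_n$ gives $F_n^\lambda\le T_n-\lambda y_0+\ell^C\sigma_n$ w.o.p. Since $H(\lambda)+\lambda s=g(s)$, \eqref{ptlsigma} now proves \eqref{upper}. The upper bounds in \eqref{relation} follow.

\emph{The mean.} By Lemma \ref{barrier}, $ng(s)-\E T_n\ge\Psi_n^\lambda(\fl{ns})\ge c/\eta_n-C\gtrapprox\sigma_n$.

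\emph{The variance.} Let $y=\fl{ns}$, $k=\fl{n/2}$ and $x=\fl{\ell^{-C_3}\sigma_n^2}$, where $C_3$ is large. Note that $\sigma_k\ge\sigma_n/2$, and that $x\ge2$ by Lemma \ref{quarter}. The variable $T'=G_n(x,y+x)$ has the law of $T_n$, and
\[
T'-T_n=\big[G_n(x,y)-G_n(0,y)+\lambda x\big]-\big[G_n(x,y)-G_n(x,y+x)+\lambda x\big].
\]
By Lemma \ref{incr}(a), the first bracket is within $C\eta_nx$ in $L^1$ of $B_k^\lambda(x)$, which depends on the bottom $k$ rows. The second bracket is the image of the first under a rotation by $180$ degrees. So it is equally close to a mean zero variable that depends on the top $k$ rows. By independence, Jensen's inequality and Lemma \ref{incr}(b),
\[
2\sqrt{\Var T_n}\ge\E(T'-T_n)^+\ge\E B_k^\lambda(x)^+-C\eta_nx\ge c\sqrt x\gtrapprox\sigma_n .
\]

\emph{The transversal fluctuation.} Let $n^\delta\le r\le n/2$, so that $\log r$, $\log(n-r)$ and $\ell$ are comparable. Keep $y=\fl{ns}$, and put $z_0=\fl{rs}$ and $x=\fl{\ell^{-C_3}\sigma_r^2}$. The column $\Gamma_r$ maximizes
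\[
S(z)=G_r(z)+G_{(z,r+1),(y,n)},\qquad0\le z\le y .
\]
The difference $S(z_0+x)-S(z_0)$ is the sum of the independent variables
\[
G_r(z_0+x)-G_r(z_0)-\lambda x\qquad\text{and}\qquad G_{(z_0+x,r+1),(y,n)}-G_{(z_0,r+1),(y,n)}+\lambda x .
\]
By \eqref{rotate} and Lemma \ref{incr}(a), the first has mean $O(\eta_rx)$. Apply Jensen's inequality to it, and apply both parts of Lemma \ref{incr} at height $n-r$ to the second. Since $\sigma_{n-r}\ge\sigma_r$, we obtain
\[
\E\big(S(z_0+x)-S(z_0)\big)^+\ge c\sqrt x-C(\eta_r+\eta_{n-r})x\gtrapprox\sigma_r .
\]
The positive part on the left is at most $S(\Gamma_r)-S(z_0)$. Apply \eqref{profile} to both terms of $S$, using \eqref{rotate} for the second. The terms linear in $\lambda$ cancel. With $e=\E|\Gamma_r-z_0|$, we find
\[
\sigma_r\lessapprox e/\sigma_r+\sqrt e+1 .
\]
Hence $e\gtrapprox\sigma_r^2$. This proves \eqref{level}, and the choice $r=\fl{n/2}$ completes the proof of \eqref{relation}. \qed

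\section{Proof of Theorem \ref{main1}}\label{pf1}

By Theorem \ref{main2}, and since $\E T_n\le ng(s)$, it is enough to estimate $\sigma_n$.

\emph{Parts} (i) \emph{and} (iii). A concave function is twice differentiable almost everywhere. At such a point $s$, with $\lambda=g'(s)$, we have $g(s+u)\ge g(s)+\lambda u-Cu^2$ for small $u$. So $H(\lambda+t)\ge H(\lambda)-st+t^2/(4C)$ for small $t$. Since $\sigma_n\to\infty$, \eqref{sigma} gives $\sigma_n\ge cn^{1/3}$. If $g''(s)\ne0$, then also $g(s+u)\le g(s)+\lambda u-cu^2$ for small $u$. By concavity, $H(\lambda+t)\le H(\lambda)-st+t^2/(4c)$ for small $t$, and so $\sigma_n\le Cn^{1/3}$.

\emph{Part} (ii). Suppose that $g$ is not affine on an interval $J$. Then there is an interval of tilts $\Lambda=[\lambda_0-4\eps_0,\lambda_0+4\eps_0]$, with $0<\eps_0\le1$, all of whose dual directions lie in $J$. Let $\eps_k=2^{-k}\eps_0$ and $\kappa=\eps_0^{-2}\Delta_{\eps_0}H(\lambda_0)$. Strict convexity gives $\kappa>0$. We have
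\[
\Delta_{2\eps}H(t)=\Delta_\eps H(t-\eps)+2\Delta_\eps H(t)+\Delta_\eps H(t+\eps).
\]
By the intermediate value theorem, we can choose tilts $\lambda_k$ inductively with $|\lambda_k-\lambda_{k-1}|\le\eps_k$ and
\begin{equation}\label{nested}
\int_0^{\eps_k}\big(\vs(\lambda_k-t)-\vs(\lambda_k+t)\big)\,dt=\Delta_{\eps_k}H(\lambda_k)=\kappa\eps_k^2 .
\end{equation}
They converge to a tilt $\lambda$ with $|\lambda-\lambda_k|\le\eps_k$. Let $d(t)=\vs(\lambda-t)-\vs(\lambda+t)$. By \eqref{nested}, $d(2\eps_k)\ge\kappa\eps_k$.

For an upper bound on $d$, we must rule out a large change of $\vs$ near the ends of $[\lambda_k-\eps_k,\lambda_k+\eps_k]$. Let $k$ be large, and put $N=\eps_k^{-3}$, $t_k=\eps_k\ell^{-A'-1}$ and $M=\kappa\eps_k^2/t_k$. By \eqref{nested},
\[
\vs(\lambda_k-\eps_k+t_k)-\vs(\lambda_k+\eps_k-t_k)\le M .
\]
Apply Lemma \ref{balance}, with the lower signs, to the pair $(\lambda',\vs(\lambda'))$ where $\lambda'=\lambda_k+\eps_k-t_k$. Take $\eps=\eps_k$, $\eta=2t_k$ and $n=\fl{1/(M\eps_k^2)}\le N$. Then $n\eps^2d_+(\eps)\le1$ and $\eps>\ell^{A'}\eta$, so \eqref{heavy} must fail. This means that
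\[
\vs(\lambda_k+\eps_k-t_k)-\vs(\lambda_k+\eps_k+t_k)\le\frac{\ell^A}{n\eta^2}\lessapprox t_k .
\]
The upper signs give the same bound at the other end. Adding the three bounds yields $d(t_k)\lessapprox t_k$. The ratios $t_k/t_{k+1}$ are bounded, so for all small $t$,
\[
ct\le d(t)\le t\,(\log(1/t))^C .
\]
By \eqref{dsigma}, $cn\le\sigma_n(\lambda)^3\lessapprox n$. Thus \eqref{kpz} holds for a direction dual to $\lambda$, and this direction lies in $J$. \qed

\section{Proofs of the lemmas}\label{lemmas}

\subsection{Proof of Lemma \ref{apriori}}

(a) The maximum defining $G_n(y)$ is over at most $\binom{y+n}{n}$ paths, each with $y+n$ weights. When $y/n$ is large, \eqref{A1} shows that a given path has weight at least $\frac12(m+\lambda_*)y$ with probability at most $e^{-2cy}$, while the number of paths is at most $e^{cy}$. This proves the first bound. Summing it over $y\ge Y=\fl{t/\lambda_*}$ shows that, outside an event of probability $Ce^{-ct}$, every geodesic ends before column $Y$ and $F_n^\lambda\le G_n(Y)\le t$.

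(b) We use Talagrand's inequality \cite{Talagrand}: a convex $L$-Lipschitz function of independent random variables with values in $[0,D]$ deviates from its median by more than $t$ with probability at most $4e^{-ct^2/(LD)^2}$. Let $Y=Cn+\ell^2$. W.o.p., $F_n^\lambda$ equals the maximum over paths in $[0,Y]\times[1,n]$ with the weights truncated at $\ell^2$. That maximum is convex and $\sqrt{Y+n}$-Lipschitz. Hence w.o.p.
\[
|F_n^\lambda-\E F_n^\lambda|\le C\ell^4\sqrt n .
\]
Concatenation shows that $\E F_n^\lambda$ is superadditive. Now cut a $(\lambda,2n)$-geodesic at row $n$, and apply the last display with $N=n$ to all starting points $(a,n+1)$ with $0\le a\le Cn$. This gives
\[
2\E F_n^\lambda\le\E F_{2n}^\lambda\le2\E F_n^\lambda+C\sqrt n\,\log^4(n+1).
\]
By (a) and the shape theorem, $\E F_n^\lambda/n\to H(\lambda)$. Summing over the heights $n,2n,4n,\dots$ gives $0\le nH(\lambda)-\E F_n^\lambda\le C\sqrt n\log^4(n+1)$. No constant depends on $\lambda\ge\lambda_*$. \qed

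\subsection{Proof of Lemma \ref{unit}}

The lower bound is $B_n^\lambda(1)\le\lambda$. If a $(\lambda,n)$-geodesic visits $k$ sites of column $0$, then moving that part of it to column $1$ shows that $F_n^\lambda(0)-F_n^\lambda(1)\le\sum_{j\le k}\omega_{0,j}$. W.o.p.\ this sum is at most $k\ell^2$. So it suffices to show that w.o.p.\ the rightmost $(\lambda,n)$-geodesic $\gamma$ visits at most $\ell^{80}$ sites of column $0$. We may assume $n\ge\ell^{80}$.

By \eqref{martin}, $H(\lambda')-m\sim(\Var\omega)/\lambda'$ as $\lambda'\to\infty$. Let $\lambda_i=2^i\lambda_0$, where $\lambda_0$ is a large constant exceeding $1$ and $\max\Lambda$. The chord slopes $s_i=(H(\lambda_i)-H(\lambda_{i+1}))/\lambda_i$ then satisfy $s_i-s_{i+1}\ge c4^{-i}$.

Let $h_0=n$ and $h_{i+1}=\fl{h_i^{3/4}}$, and let $\gamma_i$ be the rightmost $(\lambda_{2i},h_i)$-geodesic. Consider the indices $i$ with $h_i\ge\ell^{80}$. They satisfy $i\le4\log\ell$, and so $s_{2i}-s_{2i+1}\ge\ell^{-12}$. By \eqref{localize} and Lemma \ref{apriori}, w.o.p.\ for all such $i$,
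\[
X_{h_{i+1}}(\gamma_i)\ge h_{i+1}s_{2i}-3\ell^5\sqrt{h_i}>h_{i+1}s_{2i+1}+3\ell^5\sqrt{h_i}\ge X_{h_{i+1}}(\gamma_{i+1})\ge0 .
\]
Rightmost geodesics from a common starting point to ordered points of a row are ordered. Thus $\gamma_i$ lies weakly to the right of $\gamma_{i+1}$ up to row $h_{i+1}$, and it has left column $0$ by that row. Since $\lambda\le\lambda_0$, the path $\gamma$ lies weakly to the right of $\gamma_0$. For the last such index, $h_{i+1}<\ell^{80}$, which proves the claim. \qed

\subsection{Proof of Lemma \ref{summable}}

Fix a small $\kappa>0$. The value $V_j(x)$ is at least $\zeta_x$. It is at most a translate of $F_{n-j+1}^{\lambda-\kappa}$ plus $\sup_{y\ge x}(\zeta_y-\kappa(y-x))$. By Lemma \ref{apriori}(a), $\P(|V_j(x)|>t)\le Ce^{-ct}$ for $t\ge Cn$, and the same holds for $M$. On $[-M,M]^2$, both coordinates of $\Phi_{j,y}$ are bounded below by the value of a vertical path. They are bounded above by
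\[
G_n(y)+M+\lambda+|V_1(0)|+|V_1(b)|,
\]
because $W_j\le V_j+\lambda$. This gives the moment bounds.

Let $y>b$. Vertical paths avoid $(y,j)$ and give $a_0\ge\zeta_0$ and $\tilde a_0\ge\zeta_b$. Each of $a_1,a_2,\tilde a_1,\tilde a_2$ is at most $G_n(y)-\lambda(y-b)$. So $\Phi_{j,y}$ is constant on $[-M,M]^2$ whenever
\[
G_n(y)-\lambda(y-b)+M<\min(\zeta_0,\zeta_b).
\]
For $y\ge C(n+b)$, this fails with probability at most $Ce^{-cy}$, by Lemma \ref{apriori}(a) and the tail bound for $M$. The same argument with $|\zeta_y|+|\zeta_{y+1}|+\mu$ in place of $M$ applies to $\cS_{n+1,y}$. \qed

\end{document}
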